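\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmarginratio=1:1,textwidth=16cm,textheight=22cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathsf G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title[Uniqueness and synchronization on convex domains]{Uniqueness and synchronization for nonlinear Schr\"odinger equations and systems on convex domains with a centre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lane--Emden equation; convex domains; uniqueness; cooperative systems; $K$-wise interactions; Gibbs measures on trees}
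\subjclass[2020]{35A02, 35J61, 35J57; 52A40, 60K35}

\begin{document}

\begin{abstract}
A conjecture of Kawohl and Dancer asserts that the subcritical Dirichlet problem for $-\Delta u+\lambda u=u^p$ has only one positive solution on a bounded convex domain. We prove it for all $\lambda\ge0$ and all subcritical integers $p\ge2$, on every convex domain whose isometries have a single common fixed point. This includes all centrally symmetric convex domains and all regular polytopes.

On the same domains, we show that every positive solution of a subcritical cooperative system with homogeneous polynomial potential and equal nonnegative linear coefficients is synchronized, for any number of components and any coupling. For a pure $K$-wise interaction, the positive solution is unique even when the linear coefficients differ.

The proof represents a solution by Brownian paths along the edges of a regular tree. Such a random configuration is shown to be unique by means of a strict form of the Gaussian (B) inequality.
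\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the classification of the positive solutions of
\begin{equation}\label{system}
\begin{cases}
-\Delta u_i+\lambda_iu_i=\mu_iu_i^{Kq-1}+\beta u_i^{q-1}\displaystyle\prod_{j\ne i}u_j^q&\text{in }\Omega,\\
u_i\in H_0^1(\Omega),
\end{cases}\qquad i=1,\dots,K,
\end{equation}
where $\Omega\subset\R^N$ is a bounded domain and $\mu_i,\beta>0$. The case $K=q=2$ is the classical pair of cubic Schr\"odinger equations. For $K\ge3$ all the components interact at once, as happens for three waves in a quadratic medium. This $K$-wise interaction was studied by Giaretto and Soave \cite{GS} for subcritical exponents, and by Fan, Giaretto and Soave \cite{FGS} for the critical one.

Suppose that all the $\lambda_i$ equal $\lambda$, and put $p=Kq-1$. A solution is \emph{synchronized} if it has the form $(\ell_1\omega,\dots,\ell_K\omega)$, where
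\begin{equation}\label{scalar}
-\Delta\omega+\lambda\omega=\omega^p,\qquad\omega>0\ \text{ in }\Omega,\qquad\omega\in H_0^1(\Omega).
\end{equation}
By \cite[Theorems 1.4 and 1.5]{FGS}, ground states are synchronized above a sharp coupling threshold, and their amplitudes are unique for large $\beta$. Both facts persist for subcritical exponents \cite[Remark 1.6]{FGS}. Three questions remain: whether $\omega$ is unique when $\Omega$ is not a ball, whether there are positive solutions which are not synchronized, and what happens for distinct $\lambda_i$.

The first question is much older than the system. In a ball, uniqueness for \eqref{scalar} follows from radial symmetry and ODE arguments \cite{GNN,Kw,AY}, while it fails on dumbbell-shaped domains \cite{Da}. Kawohl \cite{Ka} and Dancer \cite{Da} conjectured that it holds on convex domains. In the plane, with $\lambda=0$, it is known for least energy solutions \cite{Lin}, for large $p$ \cite{DGIP,KS}, and for domains with two orthogonal axes of symmetry \cite{Da,DGP}. A computer-assisted proof covers the square with $p=2$ and $\lambda\le0$ \cite{MPPR}. For $N\ge3$, the results known to us outside the ball are perturbative. They require $\Omega$ to be close to a ball \cite{Zou}, or $p$ to be close to an end of the subcritical range \cite{DGP,Gr,LWZ}, or $\lambda$ to be large \cite{Da2}.

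For the cubic pair on $\R^N$, the second question is Sirakov's conjecture \cite{Si}. It was proved for strong coupling by Wei and Yao \cite{WY}, and in the whole weak coupling range by Chen, Liu, Wei and Yang \cite{CLWY}. On suitable domains, however, there are positive solutions which are not synchronized \cite{BHW}. As for distinct coefficients, Chen and Wang \cite{CW} recently obtained uniqueness for a quadratic system of two equations in the whole space. In these whole-space problems, positive solutions are radial.

Here we answer the three questions, for subcritical polynomial nonlinearities, on a class of convex domains where no reduction to an ODE is available. For the third one we treat the pure $K$-wise interaction.

\subsection{Notation and main results}

Let $N\ge2$, and let $2^*=2N/(N-2)$, with $2^*=\infty$ if $N=2$. Throughout the paper we assume that
\begin{equation}\label{centre}\tag{C}
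\begin{gathered}
\Omega\subset\R^N\text{ is bounded, open and convex, and the isometries of $\R^N$}\\
\text{which preserve $\Omega$ have exactly one common fixed point.}
\end{gathered}
\end{equation}
No smoothness is required. A bounded convex domain satisfies \eqref{centre} if it is centrally symmetric, if it is a regular polytope, or if it is planar and invariant under a nontrivial rotation. In particular, $\Omega$ need not have any hyperplane of symmetry.

\begin{theorem}\label{thm:scalar}
Assume \eqref{centre}. Let $\lambda\ge0$, and let $p$ be an integer with $2\le p<2^*-1$. Then \eqref{scalar} has exactly one solution.
\end{theorem}

The admissible exponents are
\[
\begin{array}{c|c}
N&p\\ \hline
2&2,3,4,\dots\\
3&2,3,4\\
4,\,5&2
\end{array}
\]
so that, for instance, the cubic equation has a unique positive solution in every box and in every ellipsoid of $\R^3$.

We next consider systems with equal linear coefficients. A solution is called \emph{positive} if all its components are positive.

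\begin{theorem}\label{thm:sync}
Let $\Omega$, $\lambda$, $p$ be as in Theorem \ref{thm:scalar}, and let $\omega$ be the solution of \eqref{scalar}. Let $F$ be a homogeneous polynomial of degree $p+1$ on $\R^K$ with nonnegative coefficients. Then the positive solutions of
\begin{equation}\label{gradient}
-\Delta u_i+\lambda u_i=\partial_iF(u_1,\dots,u_K),\qquad u_i\in H_0^1(\Omega),\qquad i=1,\dots,K,
\end{equation}
are exactly the maps $(\ell_1\omega,\dots,\ell_K\omega)$ with $\boldsymbol\ell\in(0,\infty)^K$ and $\nabla F(\boldsymbol\ell)=\boldsymbol\ell$.
\end{theorem}

\begin{remark}
Let $q$ be an integer with $3\le Kq<2^*$, and let $\lambda_i=\lambda\ge0$. For every $\beta>0$, Theorem \ref{thm:sync} identifies all the positive solutions of \eqref{system}, whatever their energy, with the positive solutions of the algebraic system
\[
\mu_i\ell_i^{Kq-2}+\beta\ell_i^{q-2}\prod_{j\ne i}\ell_j^q=1,\qquad i=1,\dots,K.
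\]
If $K=q=2$, this system is linear in $\ell_1^2,\ell_2^2$. It has exactly one positive solution when $\beta<\min\{\mu_1,\mu_2\}$ or $\beta>\max\{\mu_1,\mu_2\}$. Thus the analogue of Sirakov's conjecture holds on all domains of $\R^2$ and $\R^3$ satisfying \eqref{centre}.
\end{remark}

If the $\lambda_i$ differ, there is no scalar reduction. Multiplying the components of \eqref{system} by $\beta^{1/(Kq-2)}$ and letting $\beta\to\infty$, one is led to the system without self-interactions. We can treat it with a different exponent for each component.

\begin{theorem}\label{thm:pure}
Assume \eqref{centre}. Let $K\ge1$ and $\lambda_1,\dots,\lambda_K\ge0$, and let $q_1,\dots,q_K$ be positive integers with $3\le q_1+\dots+q_K<2^*$. Then
\begin{equation}\label{pure}
-\Delta u_i+\lambda_iu_i=u_i^{q_i-1}\prod_{j\ne i}u_j^{q_j},\qquad u_i\in H_0^1(\Omega),\qquad i=1,\dots,K,
\end{equation}
has exactly one positive solution.
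\end{theorem}

This covers the three-wave system, $K=3$ and $q_i=1$, in all dimensions $2\le N\le5$.

Let us describe the proof for \eqref{scalar}. If $H$ is the Dirichlet heat kernel, the equation reads
\[
\omega(x)=\int_0^\infty\!\!\int_\Omega e^{-\lambda t}H(t,x,y)\,\omega(y)^p\,dy\,dt .
\]
For integer $p$, this is the consistency condition for a probability measure on the $(p+1)$-regular tree, in which each vertex carries a point of $\Omega$ and each edge carries a time. The local conditional laws of this measure do not depend on $\omega$. It is therefore enough to show that they determine at most one invariant measure. We use two convexity properties, which hold separately but not jointly. For fixed times, the weight of a configuration is log-concave in the positions. On a finite graph, once the positions are integrated out, the weight is log-concave in the logarithms of the times. The second property is transferred to the tree by finite approximation.

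Several ingredients are borrowed. The passage from a fixed point equation to a Markov chain on a tree is Zachary's construction \cite{Za}, and the Brownian edges are in the spirit of Symanzik's representation \cite{Sy}. The second convexity property is the (B) inequality of Cordero-Erausquelin, Fradelizi and Maurey \cite{CFM}. We follow their proof, with general symmetries as in \cite{BC}, and extract a remainder which is uniform over all graphs. Coupling two Gibbs measures by a common noise is the method of Funaki and Spohn \cite{FS}. The finite approximation of free group actions is due to Bowen \cite{Bo} and Kechris \cite{Ke}.

\begin{remark}
We do not prove the conjecture of Kawohl and Dancer in full. The tree requires an integer exponent, and the (B) inequality requires a centre. The condition $\lambda\ge0$ makes $e^{-\lambda t}$ log-concave in $\log t$. In particular, the critical problem of \cite{FGS}, in which the linear coefficients are negative, is not covered.
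\end{remark}

\subsection*{Structure of the paper}
Section \ref{sec:heat} collects properties of the heat kernel. Section \ref{sec:finite} contains the concavity estimate on finite graphs. In Section \ref{sec:tree} we prove the uniqueness of invariant states on the tree. Theorems \ref{thm:scalar}, \ref{thm:sync} and \ref{thm:pure} are deduced in Section \ref{sec:proofs}.

\section{The heat kernel of a convex domain}\label{sec:heat}

We place the fixed point in \eqref{centre} at the origin. It is the barycentre of $\Omega$, so $\overline B_{2r_0}\subset\Omega$ for some $r_0>0$. We set
\[
\|x\|:=\inf\{r>0:x\in r\Omega\},\qquad\delta(x):=1-\|x\|,
\]
and note that $\dist(x,\partial\Omega)\ge2r_0\delta(x)$ in $\Omega$. The isometries preserving $\Omega$ form a compact group $\mathfrak S\subset O(N)$. It acts diagonally on $(\R^N)^n$, with no nonzero fixed vector. A function is called \emph{symmetric} if it is invariant under this action.

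The origin lies in the convex hull of every orbit. Hence a symmetric log-concave function is maximal at $0$, and nonincreasing along the rays from $0$. By Pr\'ekopa's theorem \cite{Pr}, integrating out some of its $\R^N$-valued variables gives again a symmetric log-concave function. Monotonicity along rays has two consequences.
\begin{itemize}
\item[(S1)] If a random point $X\in\Omega$ has a symmetric log-concave density, then $\Prob(\delta(X)<\eps)\le1-(1-\eps)^N\le N\eps$ for $0<\eps<1$.
\item[(S2)] Let $Y\in\R^N$ have density $e^{-|y|^2/2}\rho(y)$, where $\rho$ is symmetric, log-concave, and vanishes for $|y|>L$, with $0<L\le\infty$. Then $|Y|$ is stochastically dominated by the norm of a standard Gaussian vector conditioned on $\{|y|\le L\}$.
\end{itemize}

Let $H$ be the kernel of $e^{t\Delta}$ in $\Omega$ with Dirichlet conditions, and let $\nu>0$ be the first Dirichlet eigenvalue. Then
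\[
H=H_0\,Q,\qquad H_0(t,x,y)=(4\pi t)^{-N/2}e^{-|x-y|^2/(4t)},
\]
where, $W$ being a standard Brownian bridge in $\R^N$,
\begin{equation}\label{bridge}
Q(t,x,y)=\Prob\bigl((1-\theta)x+\theta y+\sqrt{2t}\,W_\theta\in\Omega\ \text{ for all }\theta\in[0,1]\bigr).
\end{equation}
Moreover, $H\le Ce^{-\nu t}$ for $t\ge1$. We write $\nabla H$ for the gradient in $(x,y)$, and we define
\[
b(s,x,y):=\partial_s\log H(e^s,x,y).
\]

\begin{lemma}\label{lem:heat}
The following statements hold, with $C=C(\Omega)$ and $t=e^s$.
\begin{enumerate}
\item The function $Q(t,\cdot,\cdot)$ is symmetric and log-concave, and $-\log H(t,\cdot,\cdot)$ is strictly convex on $\Omega^2$. Moreover, $H(t,x,y)\le C_t\dist(x,\partial\Omega)$.
\item $0\le-\log Q(t,x,y)\le C\bigl(1+t+|\log\delta(x)|+|\log\delta(y)|\bigr)$.
\item $|b(s,x,y)|\le C\bigl(1+t+|x-y|^2/t+|\log\delta(x)|+|\log\delta(y)|\bigr)$.
\item $\int_0^\infty\iint_{\Omega^2}|\nabla H|\,dx\,dy\,dt<\infty$.
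\end{enumerate}
\end{lemma}

\begin{proof}
(1) Symmetry is clear. Log-concavity follows from \eqref{bridge}, since Gaussian measures are log-concave; see also \cite{BL}. The upper bound follows by comparison with a supporting half-space. The function $H$ solves $2\partial_tH=\Delta_xH+\Delta_yH$, so it is real analytic in $(x,y)$. If $\log H(t,\cdot,\cdot)$ were affine on a segment, it would be affine on a whole chord of the bounded set $\Omega^2$. This is impossible, because $H$ vanishes at the ends of the chord.

(2) The event in \eqref{bridge} can be written as $\{W\in rA\}$, where $r=t^{-1/2}$ and $A$ is a convex set of paths containing $0$. Therefore
\begin{equation}\label{inr}
Q\ \text{ is nondecreasing and log-concave as a function of }r=t^{-1/2}.
\end{equation}
It is thus enough to prove (2) for $t$ larger than a constant $T(\Omega)\ge1$. The segment from $0$ to $x$ is covered by a chain of at most $C(1+|\log\delta(x)|)$ balls with geometrically decreasing radii, whose concentric quadruples lie in $\Omega$. The sum of their squared radii is bounded. We apply the parabolic Harnack inequality along this chain, and along the analogous one for $y$. Since $H(t,0,0)\ge ce^{-\nu t}$, we obtain
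\[
Q(t,x,y)\ge H(t,x,y)\ge c\,\delta(x)^C\delta(y)^Ce^{-\nu t}\qquad\text{for }t\ge T(\Omega).
\]

(3) By \eqref{inr},
\[
0\le-t\,\partial_t\log Q=\tfrac r2\,\partial_r\log Q\le\log Q(t,x,y)-\log Q(4t,x,y)\le-\log Q(4t,x,y).
\]
Since $b=|x-y|^2/(4t)-N/2+t\,\partial_t\log Q$, the estimate follows from (2).

(4) The function $H(t,\cdot,y)$ is unimodal on each line. Hence, with $x=(x_1,x')$,
\[
\int_\Omega|\partial_{x_1}H|\,dx=2\int\sup_{x_1}H\,dx'.
\]
This is at most $Ct^{-1/2}$ because $H\le H_0$, and at most $Ce^{-\nu t}$ for $t\ge1$. The other derivatives are treated in the same way.
\end{proof}

\section{Concavity on finite graphs}\label{sec:finite}

Fix an integer $d\ge3$. Let $\G=(V,E)$ be a finite $d$-regular graph without loops; multiple edges are allowed. For $X\in\Omega^V$ and an edge $e$ with endpoints $v,w$, we write $X_e=(X_v,X_w)$. For $s\in\R^E$ we always put $t_e=\exp(s_e)$. Define
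\[
Z_\G(s):=\int_{\Omega^V}\prod_{e\in E}H(t_e,X_e)\,dX,
\]
and let $\Prob_s$ be the probability measure on $\Omega^V$ whose density is proportional to the integrand. This density is symmetric and log-concave, and
\begin{equation}\label{derivative}
\partial_{s_e}\log Z_\G(s)=\E_s\,b(s_e,X_e).
\end{equation}

\begin{lemma}\label{lem:moments}
With a constant $C$ independent of $\G$ and $s$, we have
\[
\Prob_s(\delta(X_v)<\eps)\le N\eps,\qquad\E_s\,b(s_e,X_e)^2\le C(1+t_e^2),
\]
\[
\sum_{e\in E}\E_s|\nabla\log H(t_e,X_e)|\le C\sum_{e\in E}\bigl(1+t_e+t_e^{-1/2}\bigr).
\]
\end{lemma}

\begin{proof}
The first bound is (S1). By Lemma \ref{lem:heat}-(1) and Pr\'ekopa's theorem, (S2) applies to $(X_v-X_w)/\sqrt{2t_e}$, which therefore has uniformly bounded moments. The second bound now follows from Lemma \ref{lem:heat}-(3). We also get $\E_s|\nabla\log H_0(t_e,X_e)|\le Ct_e^{-1/2}$.

It remains to estimate the gradient of $k_e:=-\log Q(t_e,\cdot)$. This function is convex, nonnegative and minimal at $0$. Hence, for $z\in\Omega^2$, we have $z\cdot\nabla k_e(z)\ge0$ and
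\[
r_0|\nabla k_e(z)|\le z\cdot\nabla k_e(z)+\sup_{|z'|\le r_0}k_e(z')\le z\cdot\nabla k_e(z)+C(1+t_e).
\]
An integration by parts along the rays of $\Omega^V$ gives
\[
\sum_{e=vw}\E_s\Bigl[\frac{|X_v-X_w|^2}{2t_e}+X_e\cdot\nabla k_e(X_e)\Bigr]=N|V|\le N|E|,
\]
and the third bound follows.
\end{proof}

\begin{proposition}\label{prop:concave}
There is $\psi\in C^2(\R)$ with $\psi''>0$, depending only on $\Omega$, such that
\[
s\longmapsto\log Z_\G(s)+\sum_{e\in E}\psi(s_e)
\]
is concave on $\R^E$ for every $\G$.
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1:} reduction to finite dimension.

By the L\'evy--Ciesielski construction, the path in \eqref{bridge} can be written as
\[
(1-\theta)x+\theta y+\sum_{j\ge1}\zeta_j\Phi_j(\theta).
\]
Here the $\Phi_j$ are the Schauder functions, and the $\zeta_j$ are independent centred Gaussian vectors with covariance $2t\,\mathrm{Id}$. The function $\Phi_1$ is the tent of height $1/2$. The sum over $j<2^m$ gives the polygon inscribed in the path at the dyadic points of rank $m$. Since $\Omega$ is convex, the probability $Q_m$ that this polygon lies in $\Omega$ decreases with $m$. Its limit is $Q$, because a bridge which touches $\partial\Omega$ almost surely crosses a supporting hyperplane.

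In the definition of $Z_\G$, replace $Q$ by $Q_m$ and insert the factor $\exp(-\frac\kappa2\sum_v|X_v|^2)$, where $m\ge1$ and $\kappa>0$. Up to the exponential of an affine function of $s$, the result is
\begin{equation}\label{Ztilde}
\widetilde Z(s)=\int_{\mathcal C}\exp\Bigl(-\sum_{e=vw}\frac{|X_v-X_w|^2+\sum_{j<2^m}|\zeta_{e,j}|^2}{4t_e}-\frac\kappa2\sum_v|X_v|^2\Bigr)dz,\qquad z=(X,\zeta).
\end{equation}
Here $\mathcal C$ is the set of those $z$ for which all the polygons lie in $\Omega$. It is bounded, open, convex, invariant under $\mathfrak S$, and independent of $s$. Concavity is preserved under pointwise limits. It is thus enough to prove the statement for $\widetilde Z$, with $\psi$ independent of $m$ and $\kappa$.

\medskip
\noindent\textbf{Step 2:} the (B) inequality with a remainder.

Fix $s$ and a direction $a\in\R^E$. Expanding the norms in coordinates, write the exponent in \eqref{Ztilde} as $-\frac12\sum_i\xi_i(z)^2$, where the $\xi_i$ are linear forms. Put $a_i=a_e$ if $\xi_i$ comes from the edge $e$, and $a_i=0$ if it comes from the last sum. In Steps 2 and 3, $\E$ and $\Prob$ refer to the probability measure on $\mathcal C$ defined by the integrand in \eqref{Ztilde}. With $f:=\sum_ia_i\xi_i^2$, we have
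\begin{equation}\label{hessian}
D^2\log\widetilde Z(s)[a,a]=\tfrac14\Var f-\tfrac12\sum_ia_i^2\,\E\,\xi_i^2 .
\end{equation}

We give the space of the variables $z$ the Euclidean norm $(\sum_i\xi_i^2)^{1/2}$, and take derivatives with respect to it. Our measure is then a standard Gaussian conditioned on a convex set. In particular \cite{BL},
\begin{equation}\label{poincare}
\E h^2\le\E|\nabla h|^2\qquad\text{for }h\in H^1(\mathcal C)\text{ with }\E h=0 .
\end{equation}
Moreover, $\xi_i(z)=\langle v_i,z\rangle$ for vectors $v_i$ such that $\sum_iv_i\otimes v_i=\mathrm{Id}$.

Let $\mathcal L=\Delta-\langle z,\nabla\rangle$, and let $U$ be the solution with zero mean of $-\mathcal LU=f-\E f$ in $\mathcal C$, with Neumann conditions. Since $\mathcal C$ is convex, $U\in H^2(\mathcal C)$ and
\[
\E(\mathcal LU)^2\ge\E\bigl[|D^2U|^2+|\nabla U|^2\bigr].
\]
This is the integrated Bochner formula, whose boundary term is nonnegative on a convex set. Nonsmooth sets are covered by approximation, as in \cite[Section 3.2]{Gri}. Put $g_i:=\langle v_i,\nabla U\rangle$. Since $\Var f=\E\langle\nabla f,\nabla U\rangle=\E(\mathcal LU)^2$, we find
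\begin{equation}\label{variance}
\Var f=2\,\E\langle\nabla f,\nabla U\rangle-\E(\mathcal LU)^2\le\sum_i\E\bigl[4a_i\xi_ig_i-|\nabla g_i|^2-g_i^2\bigr].
\end{equation}
The measure, the norm and $f$ are invariant under $\mathfrak S$, and hence so is $U$. Thus $\E\nabla U$ is a fixed vector, and $\E g_i=0$ for every $i$.

The terms of \eqref{variance} with $a_i=0$ are nonpositive. In the other terms we write $g_i=a_ih_i$. Then \eqref{hessian} yields
\begin{equation}\label{remainder}
D^2\log\widetilde Z(s)[a,a]\le-\tfrac14\sum_{a_i\ne0}a_i^2\,R_i(h_i),\qquad R_i(h):=2\,\E(\xi_i-h)^2+\E\bigl[|\nabla h|^2-h^2\bigr].
\end{equation}
By \eqref{poincare}, $R_i(h)\ge0$ whenever $\E h=0$.

\medskip
\noindent\textbf{Step 3:} each edge contributes a positive remainder.

Let $J\subset\R$ be compact, and let $e=vw$ be an edge with $s_e\in J$. We claim that one of the forms $\xi_i$ coming from $e$ satisfies
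\begin{equation}\label{claim}
R_i(h)\ge c(\Omega,J)>0\qquad\text{for all }h\in H^1(\mathcal C)\text{ with }\E h=0.
\end{equation}
In this step, constants do not depend on $\G$, $m$, $\kappa$, or the times of the other edges.

The midpoint of the polygon of $e$ is $(X_v+X_w+\zeta_{e,1})/2$. Hence $Y:=\zeta_{e,1}/\sqrt{2t_e}$ satisfies $|Y|\le L$ on $\mathcal C$, with $L=L(\Omega,J)$. By (S2), $\E|Y|^2\le N\alpha^2$ for some $\alpha=\alpha(\Omega,J)\in(0,1)$. We choose a coordinate $\xi=\xi_i$ of $Y$ with $\E\xi^2\le\alpha^2$, and we fix $\eta\in(0,1-\alpha)$. The corresponding variable occurs in no other form, so $|\nabla h|\ge|\partial_\xi h|$. Given all the other variables, the law of $\xi$ is the standard Gaussian $\gamma_I$ conditioned on an interval $I\subset[-L,L]$.

We first show that, for some $r=r(\Omega,J)>0$,
\begin{equation}\label{length}
\Prob(|I|\ge r)\ge1-\eta .
\end{equation}
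By (S1), there is $\eps_0\in(0,\frac12)$ such that $\|X_v\|,\|X_w\|\le1-2\eps_0$ with probability at least $1-\eta/2$. Fix such an $X$. The polygon of $e$ is then a free Gaussian polygon conditioned on $\{M<1\}$, where $M$ is the maximum of $\|\cdot\|$ along it. Let $\Pi(\theta)$ be the free probability of $\{M<\theta\}$. Since $M$ is a convex function of the polygon, $\Pi$ is log-concave. Moreover,
\[
\Pi(1-\eps_0)\ge\Prob\bigl(\max_\theta\|\sqrt{2t_e}\,W_\theta\|<\eps_0\bigr)\ge c_0(\Omega,J)>0 .
\]
Consequently $\Pi(1-\eps)/\Pi(1)\ge c_0^{\eps/\eps_0}\ge1-\eta/2$, provided that $\eps\in(0,\eps_0)$ is small. On the event $\{M<1-\eps\}$, we can change $\xi$ by $c\,\eps$ without leaving $\mathcal C$. This proves \eqref{length}.

If $|I|\ge r$, choose $\chi\in C_c^1(I)$ with $0\le\chi\le1$, $\int\chi\,d\gamma_I\ge1-\eta$ and $|\chi'|\le C$. Then
\[
(\partial_\xi h)^2\ge2\chi\,\partial_\xi h-\chi^2\ge\chi+2\chi\,\partial_\xi(h-\xi),
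\]
and an integration by parts gives
\[
\int(\partial_\xi h)^2\,d\gamma_I\ge1-\eta-C\int|h-\xi|\,d\gamma_I .
\]
Put $\varrho^2:=\E(h-\xi)^2$. By \eqref{length}, $\E|\nabla h|^2\ge(1-\eta)^2-C\varrho$, whereas $\E h^2\le(\alpha+\varrho)^2$. Using also \eqref{poincare}, we get
\[
R_i(h)\ge2\varrho^2+\bigl[(1-\eta)^2-C\varrho-(\alpha+\varrho)^2\bigr]_+ .
\]
Since $1-\eta>\alpha$, the right-hand side has a positive minimum over $\varrho\ge0$, and \eqref{claim} follows.

By \eqref{remainder}, it now suffices to take a continuous positive $\psi''$ with $\psi''\le\frac14c(\Omega,[n,n+1])$ on $[n,n+1]$, for every $n\in\mathbb Z$.
\end{proof}

\section{Invariant states on the regular tree}\label{sec:tree}

Let $\Gamma$ be the free group with generators $g_2,\dots,g_d$, and put $g_1=1$. Let $\T$ be the graph with vertex set $\Gamma\times\{0,1\}$ in which, for $\gamma\in\Gamma$ and $1\le k\le d$, the edge $(\gamma,k)$ joins $(\gamma,0)$ to $(\gamma g_k,1)$. It is the $d$-regular tree, seen as the universal cover of two vertices joined by $d$ edges. We call $k$ the \emph{type} of the edge, and the second coordinate of a vertex its \emph{parity}. Every vertex meets one edge of each type.

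The group $\Gamma$ acts on $\T$ by left multiplication. The action is transitive on the vertices of each parity and on the edges of each type. The word \emph{invariant} will refer to this action. We set $o=(1,0)$, $\bar o=(1,1)$, and denote by $E_o$ the set of the $d$ edges at $o$.

Fix $\Lambda_1,\dots,\Lambda_d\ge0$. For an edge $e$ of type $k$, put $\Lambda_e=\Lambda_k$ and
\[
w_e(s,x,y):=t\exp(-\Lambda_et)\,H(t,x,y),\qquad t=\exp(s).
\]
Thus $\int_\R w_e\,ds$ is the Green function of $-\Delta+\Lambda_e$. A \emph{configuration} $(\sigma,s,X)$ assigns a point $X_v\in\Omega$ to each vertex, and a number $s_e\in\R$ and a label $\sigma_e$ to each edge. The labels belong to a fixed Polish space.

\begin{definition}\label{def:state}
An invariant law of $(\sigma,s,X)$ is \emph{spatially Gibbs} if $\E|\nabla\log H(t_e,X_e)|<\infty$ for every edge, and
\begin{itemize}
\item[(G1)] given $\sigma$, $s$ and the positions of the vertices of either parity, the remaining positions $X_v$ are independent, with densities $\rho_v$ proportional to $\prod_{e=vw}H(t_e,\cdot,X_w)$.
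\end{itemize}
It is a \emph{state} if, in addition, $s_e^4$, $t_e^2$, $t_e^{-1/2}$ and $b(s_e,X_e)^2$ are integrable, and
\begin{itemize}
\item[(G2)] given $\sigma$ and $X$, the $s_e$ are independent, with densities proportional to $w_e(\cdot,X_e)$.
\end{itemize}
\end{definition}

By (G1), adjacent positions are almost surely distinct, so $w_e(\cdot,X_e)$ is integrable. The aim of this section is the following result.

\begin{theorem}\label{thm:states}
Two states under which $\sigma$ has the same law are equal.
\end{theorem}

\subsection{Uniqueness of the positions}

Let $D=\R$ or $D=\Omega$, and let $\rho$ be a smooth positive probability density on $D$. If $D=\Omega$, suppose that $\rho\le C\dist(\cdot,\partial\Omega)^2$. By Lemma \ref{lem:heat}-(1), the densities in (G1) and (G2) are of this kind. Consider
\begin{equation}\label{langevin}
dY_\tau=\nabla\log\rho(Y_\tau)\,d\tau+\sqrt2\,dB_\tau,
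\end{equation}
where $B$ is a Brownian motion. There are compactly supported Lipschitz cutoffs $\chi_n\uparrow1$ with $\int|\nabla\chi_n|^2\rho\to0$. Hence this $\rho$-symmetric diffusion is recurrent, and in particular conservative \cite[Section 1.6]{FOT}. It follows that, if $Y_0$ has density $\rho$ and is independent of $B$, the unique strong solution of \eqref{langevin} stays in $D$ and is stationary.

\begin{lemma}\label{lem:noise}
Let $\rho,\rho'$ be random densities as above, and let $Y_0,Y_0'$ be random points on the same probability space. Assume that $Y_0$ has density $\rho$ given $\rho$, and that $Y_0'$ has density $\rho'$ given $\rho'$. Solve the two equations \eqref{langevin} with one Brownian motion, independent of all these data. Put $A_\tau=\nabla\log\rho(Y_\tau)$ and $A'_\tau=\nabla\log\rho'(Y'_\tau)$. Suppose that $A_0,A_0'\in L^1$ if $D=\Omega$, and that $Y_0,Y_0',A_0,A_0'\in L^2$ if $D=\R$. Then
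\[
\frac d{d\tau}\Big|_{\tau=0^+}\E|Y_\tau-Y_\tau'|^2=2\,\E\bigl[(Y_0-Y_0')\cdot(A_0-A_0')\bigr].
\]
\end{lemma}

\begin{proof}
Each of the processes $A$, $A'$ has continuous paths and a law independent of $\tau$. By uniform integrability, they are continuous in $L^1$ if $D=\Omega$, and in $L^2$ if $D=\R$. The noise cancels in $V_\tau:=Y_\tau-Y_\tau'$, so that
\[
\frac{V_\tau-V_0}\tau=\frac1\tau\int_0^\tau(A_r-A_r')\,dr\longrightarrow A_0-A_0'
\]
in the same space. We conclude by taking the scalar product with $V_\tau+V_0$. This factor tends to $2V_0$, boundedly in the first case and in $L^2$ in the second.
\end{proof}

\begin{proposition}\label{prop:positions}
Two spatially Gibbs laws under which $(\sigma,s)$ has the same law are equal.
\end{proposition}

\begin{proof}
Consider the invariant laws of $(\sigma,s,X,X')$ under which $(\sigma,s,X)$ and $(\sigma,s,X')$ have the two given laws. One of them is obtained by taking $X$ and $X'$ conditionally independent given $(\sigma,s)$. Since the marginals are fixed, these laws form a weakly compact set. Choose one which minimizes
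\[
\E|X_o-X_o'|^2+\E|X_{\bar o}-X'_{\bar o}|^2 .
\]

Attach independent Brownian motions to the vertices of parity $0$. At each such vertex $v$, use the same motion to let $X_v$ and $X_v'$ evolve by \eqref{langevin}, with the respective densities in (G1). All the other variables stay fixed. By (G1) the two marginals are preserved, and the joint law remains invariant. Hence the cost cannot fall below its initial value. With $h_e:=-\log H(t_e,\cdot)$, Lemma \ref{lem:noise} gives
\[
\sum_{e\ni o}\E\Bigl[(X_o-X_o')\cdot\bigl(\nabla_oh_e(X_e)-\nabla_oh_e(X_e')\bigr)\Bigr]\le0,
\]
where $\nabla_o$ is the gradient in the position of $o$. Exchanging the parities, we obtain the same inequality at $\bar o$.

By invariance, in the second inequality each edge at $\bar o$ can be replaced by the edge of the same type in $E_o$, and $\bar o$ by the endpoint of parity $1$ of that edge. Adding the two inequalities, we find
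\[
\sum_{e\in E_o}\E\Bigl[(X_e-X_e')\cdot\bigl(\nabla h_e(X_e)-\nabla h_e(X_e')\bigr)\Bigr]\le0 .
\]
Each $h_e$ is strictly convex by Lemma \ref{lem:heat}-(1). Thus $X_e=X_e'$ almost surely for $e\in E_o$, and by invariance $X=X'$.
\end{proof}

\subsection{Uniqueness of the times}

A finite subtree of $\T$ has a boundary comparable to its volume. For this reason, we apply Proposition \ref{prop:concave} to finite quotients of $\T$, which have no boundary.

\begin{proposition}\label{prop:monotone}
Let $(s,s',X,X')$ have an invariant law. Assume that $(s',s,X)$ and $(s,s',X')$ are spatially Gibbs, the first entry being the label. Assume also that $s_e^4$, $t_e^2$, $t_e^{-1/2}$ and their primed counterparts are integrable. Then
\begin{equation}\label{monotone}
\sum_{e\in E_o}\E\Bigl[(s_e-s_e')\bigl(b(s_e,X_e)-b(s_e',X_e')\bigr)\Bigr]+\sum_{e\in E_o}\E\Bigl[(s_e-s_e')\bigl(\psi'(s_e)-\psi'(s_e')\bigr)\Bigr]\le0 .
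\end{equation}
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1:} finite models for $(s,s')$.

The group $\Gamma$ acts on the right on the pairs $y=(s,s')$, by $(y\gamma)_e=y_{\gamma e}$, and it preserves their law. Take the product of this action with the Bernoulli shift on $[0,1]^\Gamma$. We obtain an essentially free action on a nonatomic standard probability space, which we identify with $[0,1]$. The value of $(s,s')$ on the edge $(\gamma,k)$ is then $S_k(y\gamma)$, for some measurable maps $S_k:[0,1]\to\R^2$.

The invertible measure preserving maps of $[0,1]$ form a topological group in the weak topology. Permutations of dyadic intervals are dense in this group, by the weak approximation theorem \cite{Ha}. We approximate each generator by such permutations, of a common rank tending to infinity with $n$. Since $\Gamma$ is free, they define actions $y\mapsto y\cdot_n\gamma$ which permute the finite set $\mathcal Y_n$ of the dyadic intervals of that rank. For every $\gamma\in\Gamma$ and every measurable function $\phi$,
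\begin{equation}\label{inmeasure}
\phi(y\cdot_n\gamma)\longrightarrow\phi(y\gamma)\qquad\text{in measure.}
\end{equation}

Let $\G_n$ be the graph with vertex set $\mathcal Y_n\times\{0,1\}$ in which the edge $(I,k)$ joins $(I,0)$ to $(I\cdot_ng_k,1)$. It is $d$-regular and has no loops. On the edge $(I,k)$, define $(s^n,s'^n)$ to be the average of $S_k$ over $I$. For $I$ uniformly distributed in $\mathcal Y_n$, consider the map
\[
\pi_I:\T\to\G_n,\qquad(\gamma,j)\mapsto(I\cdot_n\gamma,j),
\]
defined by the same formula on edges. The pullback of $(s^n,s'^n)$ under $\pi_I$ has an invariant law, and by \eqref{inmeasure} it converges in law to $(s,s')$. By Jensen's inequality, the moments listed in the statement are bounded uniformly in $n$. Finally, apply \eqref{inmeasure} with $\phi(y)=y$. Since the limit action is essentially free, $\pi_I$ is injective on any fixed finite set with probability tending to one.

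\medskip
\noindent\textbf{Step 2:} convergence of the positions.

Let $X^n$ have law $\Prob_{s^n}$ on $\G_n$, and be independent of $I$. The pullbacks of $(s'^n,s^n,X^n)$ have invariant laws. By Lemma \ref{lem:moments} these laws are tight, with positions in the open set $\Omega$.

We claim that every limit point is spatially Gibbs. The gradient condition follows from Lemma \ref{lem:moments} and Fatou's lemma. To check (G1), let $v_1,\dots,v_l$ be distinct vertices of the same parity, and let $\phi_1,\dots,\phi_l$ be bounded and continuous on $\Omega$. Let $\Psi$ be a bounded continuous function of finitely many edge variables and finitely many positions of the other parity. Property (G1) holds on the bipartite graph $\G_n$, and the images of the $v_j$ are distinct with probability tending to one. Hence, for the pullbacks,
\[
\E\Bigl[\Psi\prod_j\phi_j(X_{v_j})\Bigr]=\E\Bigl[\Psi\prod_j\int_\Omega\phi_j\,\rho_{v_j}\Bigr]+o(1).
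\]
Both integrands are bounded continuous functions of the configuration. The identity passes to the limit, and the claim follows.

By Proposition \ref{prop:positions}, the pullbacks converge in law to $(s',s,X)$. The same argument applies with $s$ and $s'$ exchanged.

\medskip
\noindent\textbf{Step 3:} conclusion.

By Proposition \ref{prop:concave} and \eqref{derivative},
\[
\frac1{|\mathcal Y_n|}\sum_{e\in E(\G_n)}(s^n_e-s'^n_e)\Bigl(\E_{s^n}b(s^n_e,X_e)-\E_{s'^n}b(s'^n_e,X_e)+\psi'(s^n_e)-\psi'(s'^n_e)\Bigr)\le0 .
\]
This is \eqref{monotone} for the pullbacks. For them, $b$ is bounded in $L^2$ by Lemma \ref{lem:moments}, and $s_e-s_e'$ is bounded in $L^4$. The two terms containing $b$ are therefore uniformly integrable, and their expectations converge by Step 2. The term containing $\psi'$ is nonnegative, so Fatou's lemma applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:states}]
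Consider the invariant laws of $(\sigma,s,s')$ under which $(\sigma,s)$ is distributed as in the first state, and $(\sigma,s')$ as in the second. As before, they form a nonempty weakly compact set. Choose one which minimizes the finite, lower semicontinuous cost
\[
\sum_{e\in E_o}\E(s_e-s_e')^2 .
\]
Given $(\sigma,s,s')$, sample $X$ from the conditional law of the first state given $(\sigma,s)$. Independently, sample $X'$ from the conditional law of the second state given $(\sigma,s')$. The resulting law is invariant.

Attach independent Brownian motions to the edges. On each edge, use the same motion to let $s_e$ and $s_e'$ evolve by \eqref{langevin}, with densities proportional to $w_e(\cdot,X_e)$ and $w_e(\cdot,X_e')$. By (G2), the laws of $(\sigma,s)$ and $(\sigma,s')$ are preserved, and the joint law remains invariant. Hence the cost cannot fall below its initial value. Since $\partial_s\log w_e=1-\Lambda_et+b$, Lemma \ref{lem:noise} gives
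\begin{equation}\label{optimal}
\sum_{e\in E_o}\E\Bigl[(s_e-s_e')\bigl(b(s_e,X_e)-b(s_e',X_e')\bigr)\Bigr]\ge\sum_{e\in E_o}\Lambda_e\,\E\bigl[(s_e-s_e')(t_e-t_e')\bigr]\ge0 .
\end{equation}

On the other hand, $X$ is conditionally independent of $s'$ given $(\sigma,s)$. Thus (G1) for $X$ remains true if we condition also on $s'$. The densities in (G1) do not involve $\sigma$, so $\sigma$ can then be dropped from the conditioning. This shows that $(s',s,X)$ is spatially Gibbs, and the same holds for $(s,s',X')$. From \eqref{monotone} and \eqref{optimal} we deduce that
\[
\sum_{e\in E_o}\E\Bigl[(s_e-s_e')\bigl(\psi'(s_e)-\psi'(s_e')\bigr)\Bigr]\le0 .
\]
Since $\psi'$ is strictly increasing, $s=s'$ almost surely. Therefore $(\sigma,s)$ has the same law in the two states, and Proposition \ref{prop:positions} completes the proof.
\end{proof}

\section{Classification of positive solutions}\label{sec:proofs}

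We first construct states from solutions, in a form which covers both \eqref{gradient} and \eqref{pure}. Let $\Sigma$ be a finite set of labels, and let $c:\Sigma^d\to[0,\infty)$. Suppose that the nonnegative functions $U_{k,i}\in H_0^1(\Omega)\cap L^\infty(\Omega)$, for $1\le k\le d$ and $i\in\Sigma$, satisfy
\begin{equation}\label{multilinear}
-\Delta U_{k,i}+\Lambda_kU_{k,i}=f_{k,i}:=\sum_{\mathbf i\in\Sigma^d,\ i_k=i}c(\mathbf i)\prod_{l\ne k}U_{l,i_l},
\end{equation}
and that
\[
M:=\int_\Omega\sum_{\mathbf i\in\Sigma^d}c(\mathbf i)\prod_{l=1}^dU_{l,i_l}\,dx>0 .
\]

\begin{lemma}\label{lem:construction}
There is a state such that, for every edge $e$ of type $k$, the density of $(\sigma_e,s_e,X_e)$ at $(i,s,x,y)$ is
\begin{equation}\label{edgelaw}
M^{-1}\,w_e(s,x,y)\,f_{k,i}(x)\,f_{k,i}(y).
\end{equation}
\end{lemma}

\begin{proof}
Let $A$ be a finite connected set of vertices. Denote by $E(A)$ the set of edges with both endpoints in $A$, and by $\partial A$ the set of edges with exactly one endpoint $v(e)$ in $A$. Let $k(e)$ be the type of $e$, and let $\sigma(v)\in\Sigma^d$ list the labels of the edges at $v$, ordered by type. On the variables $(\sigma_e)_{e\in E(A)\cup\partial A}$, $(s_e)_{e\in E(A)}$ and $(X_v)_{v\in A}$, consider the density
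\begin{equation}\label{density}
M^{-1}\prod_{v\in A}c(\sigma(v))\prod_{e\in E(A)}w_e(s_e,X_e)\prod_{e\in\partial A}U_{k(e),\sigma_e}(X_{v(e)}).
\end{equation}
If $A$ is a single vertex, its total mass is one.

Otherwise, let $v$ be a leaf of $A$, joined to $w\in A$ by the edge $e$. Summing over the labels of the other edges at $v$ produces the factor $f_{k(e),\sigma_e}(X_v)$. By \eqref{multilinear}, integrating this factor against $w_e$ in $s_e$ and $X_v$ gives $U_{k(e),\sigma_e}(X_w)$. We thus recover the density associated with $A\setminus\{v\}$. By Kolmogorov's theorem, the densities \eqref{density} define a law on configurations, which is invariant.

Taking for $A$ the two endpoints of $e$ gives \eqref{edgelaw}. Properties (G1) and (G2) are read off from \eqref{density}, for sets $A$ increasing to the whole tree. Finally, by \eqref{edgelaw}, the law of $(t_e,X_e)$ is bounded by $CH(t,x,y)\,dt\,dx\,dy$. Recall that $H\le H_0$, and that $H\le Ce^{-\nu t}$ for $t\ge1$. Together with Lemma \ref{lem:heat}-(3) and (4), these bounds give all the integrability conditions in Definition \ref{def:state}.
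\end{proof}

In the following proofs the nonlinearities are subcritical, so weak solutions are bounded by the usual bootstrap argument.

\begin{proof}[Proof of Theorems \ref{thm:scalar} and \ref{thm:pure}]
Theorem \ref{thm:scalar} is the case $K=1$, $q_1=p+1$ of Theorem \ref{thm:pure}. Let $d=q_1+\dots+q_K$.

Existence is classical. Since $d<2^*$, the functional $\int_\Omega\prod_ju_j^{q_j}$ attains its maximum under the constraints $\int_\Omega(|\nabla u_i|^2+\lambda_iu_i^2)=1$, and the maximizer can be taken nonnegative. It solves \eqref{pure} with all the right-hand sides divided by the maximum value. A common rescaling removes this factor, and the strong maximum principle gives positivity.

For uniqueness, choose a list $j(1),\dots,j(d)$ in which each index $j$ occurs $q_j$ times. If $\mathbf u$ is a positive solution, the functions $U_k:=u_{j(k)}$ satisfy
\[
-\Delta U_k+\lambda_{j(k)}U_k=f_k:=\prod_{l\ne k}U_l .
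\]
This is \eqref{multilinear} with a single label, $c=1$ and $\Lambda_k=\lambda_{j(k)}$. Let $\mathbf u'$ be another positive solution. By Theorem \ref{thm:states}, the states associated with $\mathbf u$ and $\mathbf u'$ coincide. Comparing the densities \eqref{edgelaw}, we find $f_k'=\theta f_k$ for every $k$, where $\theta=(M'/M)^{1/2}$. The equations then give $U_k'=\theta U_k$, and hence $f_k'=\theta^{d-1}f_k$. Since $d\ge3$, we conclude that $\theta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sync}]
By homogeneity, $\boldsymbol\ell\omega$ solves \eqref{gradient} if and only if $\nabla F(\boldsymbol\ell)=\boldsymbol\ell$. It remains to show that every positive solution $\mathbf u$ has this form.

Let $d=p+1$, $\Sigma=\{1,\dots,K\}$ and $\Lambda_k=\lambda$. Write
\[
F(\mathbf u)=\frac1d\sum_{\mathbf i\in\Sigma^d}c(\mathbf i)\,u_{i_1}\cdots u_{i_d},
\]
with $c\ge0$ invariant under permutations. Then $U_{k,i}:=u_i$ solves \eqref{multilinear}, with $f_{k,i}=f_i:=\partial_iF(\mathbf u)$ and $M=d\int_\Omega F(\mathbf u)>0$. Lemma \ref{lem:construction} provides a state.

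We construct a second state as follows. Let $\sigma$ have the same law as in the first one. Independently of $\sigma$, let $(s,X)$ be distributed according to the state associated with $\omega$. All the conditions in Definition \ref{def:state} hold, so the two states coincide by Theorem \ref{thm:states}. Comparing their laws on one edge, we obtain
\[
\frac{f_i(x)f_i(y)}M=\Prob(\sigma_e=i)\,\frac{\omega(x)^p\,\omega(y)^p}{\int_\Omega\omega^{p+1}}\qquad\text{for a.e. }(x,y)\in\Omega^2 .
\]
Hence $f_i=\ell_i\omega^p$ for a constant $\ell_i$. Therefore $(-\Delta+\lambda)(u_i-\ell_i\omega)=0$, which gives $u_i=\ell_i\omega$ and $\ell_i>0$.
\end{proof}

\section*{AI disclosure}
This paper was written by an AI system. It has not been refereed.

\end{document}
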